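\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{que}{Question}
\newtheorem{rema}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}

\begin{document}
\title{The closing lemma for geodesic flows up to a logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1983, C. Pugh and C. Robinson left open the closing problem for geodesic flows: can one create a closed geodesic near a given unit vector by a small change of the Riemannian metric? L. Rifford did so in the $C^1$ topology, and on surfaces the problem was recently solved in the $C^\infty$ topology. We prove the closing lemma in every dimension in the $C^{1,\alpha}$ topology for all $\alpha<1$, and in fact for the modulus of continuity $t\log^\beta(1/t)$ of the first derivatives, for any $\beta>2$. The perturbation is conformal and is supported in an arbitrarily small ball, and the manifold need only be complete and of finite volume. We do not reach the $C^2$ topology.
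\end{abstract}
\maketitle

\section{Introduction}

The closing lemma of C. Pugh \cite{P} states that a recurrent point of a vector field can be made periodic by a $C^1$-small perturbation. Pugh and C. Robinson \cite{PR} extended it to Hamiltonian systems, with a $C^2$-small perturbation of the Hamiltonian. Both proofs perturb in a small region of the phase space. A change of a Riemannian metric cannot be localized in this way, since it acts on all the geodesics that cross its support, whatever their direction. The following problem, discussed in \cite[\S10]{PR}, was therefore left open.

\begin{que}[Pugh and Robinson, 1983]\label{q1}
Let $v$ be a unit tangent vector of a closed Riemannian manifold $(M,g)$. Is there a metric $C^r$-close to $g$ with a closed geodesic tangent to a vector close to $v$?
\end{que}

L. Rifford \cite{R} gave a positive answer for $r=1$, and M. Bessa and M. J. Torres \cite{BT} deduced a general density theorem. For surfaces, K. Irie \cite{I} proved that the closed geodesics of a $C^\infty$-generic metric are dense in $M$, and Question \ref{q1} has just been answered for $r=\infty$ in \cite{LU} and \cite{E}. J. Xue \cite{X} obtained asymptotic density of periodic orbits near flat tori. For an arbitrary metric in dimension at least three, Rifford's theorem is the best result that we know.

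In this article we answer Question \ref{q1} for every real $r<2$, in every dimension. For $\beta>2$, let
\[
\omega_\beta(t)=t\log^\beta(1/t)\quad (0<t\le e^{-\beta}),
\]
and let $\omega_\beta$ be constant on $[e^{-\beta},\infty)$. For a function $u$ with compact support in a chart, put
\[
\|u\|_\beta=\sup|u|+\sup|Du|+\sup_{y\ne y'}\frac{|Du(y)-Du(y')|}{\omega_\beta(|y-y'|)} .
\]
This norm dominates the $C^{1,\alpha}$ norm for every $\alpha<1$. Our main result reads as follows.

\begin{thm}\label{main}
Let $(M,g)$ be a smooth complete Riemannian manifold of finite volume and dimension $n\ge2$. Let $v$ be a unit vector at a point $p$, let $U$ be a neighborhood of $v$ in $TM$, and let $W$ be a coordinate neighborhood of $p$. For any $\beta>2$ and $\varepsilon>0$, there is $u\in C_c^\infty(W)$ with $\|u\|_\beta<\varepsilon$ such that $e^{2u}g$ has a closed geodesic tangent to a vector of $U$.

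If $n\ge3$ and $q<\infty$ is given, we can also require $\|u\|_{W^{2,q}}<\varepsilon$.
\end{thm}

\begin{cor}\label{c1}
In the setting of Theorem \ref{main}, there is a smooth metric $g'$, equal to $g$ outside $W$ and with $\|g'-g\|_\beta<\varepsilon$, whose geodesic with initial vector $v$ is closed.
\end{cor}

\begin{cor}\label{c2}
If $M$ is closed, there are $C^1$ functions $u$, with $\|u\|_\beta$ arbitrarily small in a finite atlas, such that the directions tangent to closed geodesics of $e^{2u}g$ are dense in the space of all directions.
\end{cor}

V. Bangert asked whether every complete manifold of finite volume has a closed geodesic (see \cite{BM}). By Theorem \ref{main}, one appears after a small perturbation inside any prescribed ball.

Let us describe the proof. Poincar\'e recurrence gives an orbit which closes up to an error $\delta$, but its length may be of order $\delta^{-(2n-2)}$. Such an orbit crosses itself too often to leave room for our perturbation. We use instead a closed pseudo-orbit with many jumps of size $\delta$. A Poincar\'e inequality shows that there is one of length $O(\delta^{-1}\log(1/\delta))$. At a well chosen scale $\delta$, a nearly shortest one is also sparse near each of its jumps. We then remove all the jumps at once.

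The ball growing argument is related to the region growing of T. Leighton and S. Rao \cite{LR}. Selecting a good return and taking shortcuts are classical ideas of Pugh \cite{P} and S. Hayashi \cite{H}. Steering a geodesic by a conformal factor while sparing the arcs that cross it goes back to \cite{R}; see also A. Figalli and Rifford \cite{FR}.

We stress that Theorem \ref{main} falls short of the case $r=2$ of Question \ref{q1}, the exact analogue of Pugh's lemma, by the factor $\log^\beta(1/t)$. Remark \ref{rem} explains where the exponent comes from. This suggests an intermediate problem.

\begin{que}
Does Theorem \ref{main} hold for some $\beta\le2$?
\end{que}

Section 2 sets up a chart and two local lemmas, and defines the pseudo-orbits that we use. In Section 3 we construct short and sparse pseudo-orbits. Section 4 turns them into closed geodesics.

\section{Preliminaries}

Put $m=n-1$ and $d=2m$. All vector norms in coordinates are sup norms, and $|E|$ is the Lebesgue measure of $E\subset\R$. The letter $C$ and the notation $\lesssim$ refer to constants which may depend on $g,v,U,W,\beta,q$, but never on the parameters $\delta$ and $k$ below.

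\subsection{A chart}
Multiply $g$ by a large constant and take normal coordinates $(z,x)\in\R\times\R^m$ at $p$, with $v$ a positive multiple of $\partial_z$. This changes our norms by a bounded factor. We may then assume that the cube $[-10,10]^n$ lies in $W$, and that on it $g$ is as $C^2$-close to the Euclidean metric as we please.

A graph $z\mapsto(z,x(z))$ is a geodesic, up to parametrization, if and only if
\begin{equation}\label{ode}
x''=\Gamma(z,x,x'),
\end{equation}
where $\Gamma$ is smooth and $\Gamma(z,0,0)=0$. We may assume that $|\Gamma|$ and the Lipschitz constant of $\Gamma$ are at most $10^{-3}$ for $|x'|\le2$.

Let $\Sigma=\{(x,x'):|x|\le1,\ |x'|\le 1/2\}\subset\R^d$. For $\xi\in\Sigma$, let $x_\xi$ be the solution of \eqref{ode} on $[0,1]$ with data $\xi$ at $z=0$. Let $\xi^+$ be the unit tangent vector of its graph at $z=0$, oriented by increasing $z$, and let $\xi^-=-\xi^+$. Fix $0<b\le10^{-4}$ so small that $\xi^+$ is proportional to a vector of $U$ whenever $|\xi|\le5b$.

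\begin{lem}\label{cross}
Let $\xi,\xi'\in\Sigma$, $\theta=|\xi-\xi'|>0$ and $w=x_\xi-x_{\xi'}$. Then $|w|,|w'|,|w''|\le3\theta$. If $I\subset[0,1]$ is an interval and $h:I\to\R^m$ satisfies $|h|,|h'|\le\theta/20$, then
\[
\big|\{z\in I:|w(z)+h(z)|\le\rho\}\big|\le 8\rho/\theta\qquad\text{for all }\rho>0 .
\]
\end{lem}

\begin{proof}
We have $|w''|\le10^{-3}(|w|+|w'|)$. This gives the first claim, and $|w'-w'(0)|\le\theta/100$. If $|w'(0)|\ge\theta/2$, some coordinate of $w+h$ is monotone with speed at least $\theta/4$. Otherwise $|w(0)|=\theta$, and $|w+h|\ge\theta/4$ on $I$. The estimate follows in both cases.
\end{proof}

\subsection{Loops}

\begin{defn}
Let $0<\theta\le b$. A \emph{$\theta$-loop} is a finite cyclic sequence of nonconstant geodesic arcs $\gamma_1,\dots,\gamma_N$ with the following property. For each $i$ there are a sign $s$ and points $\xi,\xi'$ with
\[
|\xi|,|\xi'|<b+4\theta,\qquad |\xi-\xi'|<\theta,
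\]
such that $\gamma_i$ ends with the vector $\xi^s$ and $\gamma_{i+1}$ starts with $(\xi')^s$. We call this a \emph{jump} of sign $s$, with \emph{data} $\xi,\xi'$. We denote by $G(\theta)$ the infimum of the total lengths of $\theta$-loops.
\end{defn}

A \emph{passage} of a loop is either a jump, or an interior point of an arc at which the velocity is $\xi^\pm$ for some $\xi\in\Sigma$. In the second case both of its data are $\xi$. Consecutive passages are separated by length at least $1$. Hence $G\ge1$, and a loop of length $T$ has at most $T$ passages. A $\theta$-loop is also a $\theta'$-loop if $\theta\le\theta'\le b$.

\subsection{Turning a curve into a geodesic}
A unit speed curve is a geodesic of $e^{2u}g$, up to parametrization, if and only if its curvature vector for $g$ equals the normal component of $\nabla u$. The next lemma uses this when only half of the curve is available for the perturbation.

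\begin{lem}\label{sew}
There are $c_0,\lambda_0>0$ with the following property. Let $I\subset[0,1]$ be a closed interval of length $\lambda\le\lambda_0$, and let $E\subset I$ satisfy $|E|\ge\lambda/2$. Let $0<f\le1$ and $0<\rho\le\lambda/100$ satisfy $f\lambda^2\le c_0\rho$. Let $\bar y:I\to\R^m$ be smooth, with
\[
|\bar y|,|\bar y'|\le 1/100,\qquad |\bar y''-\Gamma(z,\bar y,\bar y')|\le f .
\]
Then there are a smooth $y:I\to\R^m$ and a smooth function $u$ such that:
\begin{enumerate}
\item $|y-\bar y|\le\rho$, and $(y,y')=(\bar y,\bar y')$ at both ends of $I$;
\item $u$ has compact support in
$\{(z,x): z\in\operatorname{int}I,\ \operatorname{dist}(z,E)\le\rho,\ |x-\bar y(z)|\le2\rho\}$;
\item $|u|\lesssim f\rho$, $|Du|\lesssim f$ and $|D^2u|\lesssim f/\rho$;
\item the graph of $y$ is a geodesic of $e^{2u}g$.
\end{enumerate}
\end{lem}

\begin{proof}
Remove from $E$ the points within $2\rho$ of $\partial I$, and mollify the indicator function of the rest at scale $\rho$. We get a function $\chi$ with
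\[
0\le\chi\le1,\qquad \textstyle\int\chi\ge\lambda/4,\qquad |\chi^{(j)}|\lesssim\rho^{-j}\quad(j\le2).
\]
Let $t\in[0,1]$ be the affine coordinate on $I$. For $A,B\in\R^m$, solve
\[
y''=\Gamma(z,y,y')+\chi(z)(A+Bt),
\]
with the data of $\bar y$ at the left end of $I$. Then $w=y-\bar y$ satisfies $w''=\chi\,(A+Bt)+\eta$, where $|\eta|\le f+|w|+|w'|$. The data also agree at the right end if and only if $\int_0^1w''dt=\int_0^1t\,w''dt=0$.

Let $\mathcal G$ be the Gram matrix of the functions $1,t$ for the measure $\chi\,dt$. This measure has density at most $1$ and mass at least $1/4$, so $\|\mathcal G^{-1}\|\le C_0$ for an absolute constant $C_0$. Our condition reads
\begin{equation}\label{fix}
(A,B)=-\mathcal G^{-1}\Big(\int_0^1\eta\,dt,\ \int_0^1t\,\eta\,dt\Big).
\end{equation}
For $|(A,B)|\le2C_0f$, Gronwall's inequality gives $|w'|\lesssim f\lambda$ and $|w|\lesssim f\lambda^2$. So $|\eta|\le2f$ if $\lambda_0$ is small. The right side of \eqref{fix} is then a continuous map of the cube $|(A,B)|\le 2C_0f$ into itself, and Brouwer's theorem gives a solution. If $c_0$ is small, (1) holds.

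The curvature vector of the graph of $y$ is normal to the graph and depends linearly on $y''-\Gamma(z,y,y')$. Its dual covector therefore has the form $\varphi(z)\cdot(dx-y'dz)$, where
\[
\varphi=\chi\,\mathcal R(z,y,y')(A+Bt)
\]
and $\mathcal R$ is a smooth matrix function determined by $g$. Since $|y''|\lesssim1$, $|y'''|\lesssim1/\rho$ and $\lambda\ge\rho$, we have $|\varphi^{(j)}|\lesssim f\rho^{-j}$ for $j\le2$.

Take $\vartheta\in C_c^\infty((-1,1)^m)$ equal to $1$ near $0$, and set
\[
u(z,x)=\varphi(z)\cdot(x-y(z))\ \vartheta\Big(\frac{x-y(z)}{\rho}\Big).
\]
Then (2) and (3) hold. Along the graph, $du=\varphi\cdot(dx-y'dz)$, which gives (4).
\end{proof}

\section{A key lemma}

From now on we assume that no closed geodesic of $g$ is tangent to a vector $\xi^+$ with $|\xi|\le5b$. Otherwise Theorem \ref{main} holds with $u=0$. We write $L=\log(1/\delta)$.

If $\zeta\in\Sigma$ and $l$ is a passage of a loop, let $d(\zeta,l)$ be the distance from $\zeta$ to the nearest datum of $l$.

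\begin{lem}\label{key}
Let $a>1$. For arbitrarily small $\delta$, there is a $\delta$-loop of length $T\lesssim L/\delta$ with the following properties.
\begin{enumerate}
\item Distinct passages have no datum in common.
\item For every fixed $R\ge1$ and every datum $\zeta$ of a jump, the number of passages $l$ with $d(\zeta,l)\le R\delta$ is bounded independently of $\delta$.
\item For every datum $\zeta$ of a jump,
\[
\sum_l\frac{\delta}{\max\{\delta,d(\zeta,l)\}}\lesssim L^a .
\]
\end{enumerate}
\end{lem}

We first prove that short loops exist at every scale.

\begin{lem}\label{short}
For all small $\delta$, we have $G(\delta)\lesssim L/\delta$.
\end{lem}

\begin{proof}
Let $Q=[-b,b]^d$. The set $\{\xi^+:\xi\in Q\}$ is transverse to the geodesic flow. Since the Liouville measure is finite, the first return map $F:Q\to Q$ is defined almost everywhere. It preserves the flux measure $\mu$, which has a smooth positive density. Its return time $\tau$ satisfies $\int\tau\,d\mu<\infty$, by Kac's formula.

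Divide $Q$ into $N=K^d$ equal cubes, called cells, with side in $[\delta/6,\delta/3)$. Two cells are \emph{neighbors} if they are equal or share a face. If $\xi$ lies in a cell $A$ and $F(\xi)$ lies in a neighbor of $A'$, we call the geodesic arc from $\xi^+$ to $F(\xi)^+$ an \emph{edge} from $A$ to $A'$. Let $D(A,A')\in[0,\infty]$ be the infimum of the lengths of chains of edges from $A$ to $A'$, with $D(A,A)=0$. A nonempty closed chain of edges is a $\delta$-loop.

For a nonempty set $S$ of cells, put
\[
\psi_S=\min\Big\{\delta^{-2},\ \min_{A\in S}D(A,\cdot)\Big\}.
\]
Let $\psi_S^*(A)$ be the maximum of $\psi_S$ over the neighbors of $A$. Regarding both as functions on $Q$, we have $\psi_S^*\circ F\le\psi_S+\tau$ almost everywhere. Since $F$ preserves $\mu$, it follows that $\int(\psi_S^*-\psi_S)\,d\mu\le\int\tau\,d\mu$. Hence
\[
\sum_{A,A'\text{ neighbors}}|\psi_S(A)-\psi_S(A')|\lesssim N .
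\]
Join any two cells by changing one coordinate at a time, in a fixed order. Each pair of adjacent cells is used by at most $KN$ of these paths. So
\[
\sum_{A,A'}|\psi_S(A)-\psi_S(A')|\lesssim KN^2\lesssim N^2/\delta .
\]
Consequently there is a constant $C_1$ such that, for all $S$ and $t$,
\begin{equation}\label{grow}
\psi_S\le t\text{ on at least }\tfrac14N\text{ cells}\ \Longrightarrow\
\psi_S\le t+C_1/\delta\text{ on at least }\tfrac34N\text{ cells}.
\end{equation}

Let $S$ be any set of at least $N/4$ cells. By \eqref{grow}, $\psi_S\le C_1/\delta$ on $3N/4$ cells. Split $S$ into two parts $S',S''$ whose sizes differ by at most one. As $\psi_S=\min\{\psi_{S'},\psi_{S''}\}$, one of the two functions is at most $C_1/\delta$ on $3N/8$ cells. By \eqref{grow}, it is at most $2C_1/\delta$ on $3N/4$ cells. Repeating this, we arrive at a single cell $A\in S$ such that
\[
D(A,\cdot)\le t_0:=C_1(2+\log_2N)/\delta\quad\text{on at least }\tfrac34N\text{ cells}.
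\]
Here we used $t_0<\delta^{-2}$. Since $S$ was arbitrary, fewer than $N/4$ cells $A$ fail to have this property.

The same holds for $D(\cdot,A)$. Indeed, if $\psi_S$ is defined with $D(\cdot,A)$, and $\psi_S^*$ is the minimum over neighbors, then $\psi_S\le\psi_S^*\circ F+\tau$, and the argument is unchanged.

Take a cell $A$ with both properties. There is $A'\ne A$ with $D(A,A')\le t_0$ and $D(A',A)\le t_0$. Therefore $G(\delta)\le2t_0\lesssim L/\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Put $\theta_j=2^{-j}$ for $j\ge j_0$, where $j_0$ is fixed and large. By Lemma \ref{short}, the positive numbers $j^{-a}\theta_jG(\theta_j)$ tend to $0$. So there are arbitrarily large $J$ such that
\begin{equation}\label{record}
J^{-a}\theta_JG(\theta_J)\le j^{-a}\theta_jG(\theta_j)\qquad(j_0\le j\le J).
\end{equation}
Let $\delta=\theta_J$, and take a $\delta$-loop of length $T<2G(\delta)$.

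These conditions persist if we slightly move the initial datum of an arc and adjust its length. A complete geodesic has only countably many data in $\Sigma$. So we can move the arcs one after another until they lie on distinct unoriented geodesics. None of these geodesics is closed, by our standing assumption. Nor can a geodesic have two opposite velocity vectors, because its velocity would then vanish halfway between them. This gives (1).

Let $\zeta$ be a datum of a jump, and let $j\ge j_0$ satisfy $\theta_j\ge16\delta$. Fix a sign, and let $\nu$ be the number of passages $l$ of this sign with $d(\zeta,l)\le\theta_j/4$. All their data are within $\theta_j/3$ of $\zeta$. Hence these data have norm less than $b+4\theta_j$, and their mutual distances are less than $\theta_j$. Cutting our loop at these passages therefore produces $\nu$ pieces, each of which is a $\theta_j$-loop. By \eqref{record},
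\begin{equation}\label{count}
\nu\le\frac{T}{G(\theta_j)}\le2\,\frac{\theta_j}{\delta}\Big(\frac Jj\Big)^a .
\end{equation}
Taking $J-j$ bounded in terms of $R$ gives (2).

For (3), group the passages dyadically according to $d(\zeta,l)$. By \eqref{count}, those with $d(\zeta,l)\le\theta_{j_0}/4$ contribute $\lesssim J^a\sum_jj^{-a}\lesssim L^a$. The others contribute $\lesssim\delta T\lesssim L$.
\end{proof}

\section{Proof of the main theorem}

Fix $a>1$ such that $\gamma:=4a-2<\beta$, and put $r_k=2^{-k}\delta$. Theorem \ref{main} will follow from the next statement.

\begin{prop}\label{prop}
Take a loop as in Lemma \ref{key}, with $\delta$ small. There are numbers $0<\rho_k\le r_k$ and finitely many smooth functions with pairwise disjoint compact supports in $W$, each carrying an index $k\ge1$, such that:
\begin{enumerate}
\item a function $u_*$ of index $k$ satisfies
\[
|u_*|+|Du_*|\lesssim\rho_k(k+L)^\gamma,\qquad |D^2u_*|\lesssim(k+L)^\gamma;
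\]
\item the supports of the functions of index $k$ have total volume $\lesssim T\rho_k^m$;
\item if $u$ is the sum of all these functions, then $e^{2u}g$ has a closed geodesic tangent to some $\xi^+$ with $|\xi|\le5b$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1. Zones.}
Let $\ell_k=ck^{-a}$, where $c$ is chosen so that $\sum_{k\ge1}\ell_k=1/4$. Let $K$ be a large integer, to be chosen after the loop.

The \emph{zone of index $1$} is the interval of length $\ell_1$ centered at $1/2$. On each side of it we lay consecutively, moving outwards, zones of indices $k=2,\dots,K$ and lengths $\ell_k$. All zones lie in $[1/4,3/4]$.

Choose a smooth function $r$ on $[0,1]$ such that:
\begin{itemize}
\item $r=0$ outside the zones, and $0\le r\le2r_K$ on the zones of index $K$;
\item $r_k\le r\le2r_k$ on the zones of index $k<K$;
\item $|r'|\lesssim r_k/\ell_k$ and $|r''|\lesssim r_k/\ell_k^2$ on the zones of index $k\le K$.
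\end{itemize}
Fix a smooth $\sigma:[0,1]\to[0,1]$ which equals $0$ to the left of the central zone and $1$ to its right. Finally, put
\[
\Lambda_k=k^{a-1}+k^a2^{-k}L^a,\qquad \rho_k=c_1r_k/\Lambda_k^2 .
\]
The small constant $c_1$ will be fixed in Step 4. The implied constants in Steps 2 and 3 do not depend on it.

\smallskip
\textbf{Step 2. A smooth closed curve.}
We name the two data of a passage $l$ as $\xi_l^0$ and $\xi_l^1$. For a jump of sign $+$, $\xi_l^0$ is the incoming datum and $\xi^1_l$ is the outgoing one. For a jump of sign $-$, we exchange these roles. For any other passage, $\xi^0_l=\xi^1_l$. In all cases the loop runs along the graph of $x_{\xi_l^1}$ over $[0,1]$. Let $\mathcal Y$ be the part of the loop that remains after these graphs are removed.

For each jump $l$ we shall choose a vector $e_l\in[-1,1]^m$. For the other passages we set $e_l=0$. Define
\[
\bar y_l=(1-\sigma)\,x_{\xi_l^0}+\sigma\,x_{\xi_l^1}+r\,e_l .
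\]
The graphs of the $\bar y_l$ and the arcs of $\mathcal Y$ form a smooth closed curve. It is a geodesic except on the graphs of jumps over the zones. For a jump $i$ we have $|\bar y_i|,|\bar y_i'|\le1/100$. On a zone of index $k$, Lemma \ref{cross} gives
\begin{equation}\label{force}
|\bar y_i''-\Gamma(z,\bar y_i,\bar y_i')|\le f_k:=Cr_k/\ell_k^2 .
\end{equation}

\smallskip
\textbf{Step 3. The choice of $K$ and of the vectors $e_l$.}
Let $i$ be a jump, and let $I$ be a zone of index $k$. For each passage $l\ne i$, put
\[
B_{il}(I)=\{z\in I:|\bar y_i(z)-\bar y_l(z)|\le20\rho_k\}.
\]
Let $B_i(I)$ be the union of these sets and of the set of $z\in I$ for which $(z,\bar y_i(z))$ is within $10\rho_k$ of $\mathcal Y$. We claim that, for suitable $K$ and $e_l$,
\begin{equation}\label{bad}
|B_i(I)|\le C_2\,\Lambda_k\ell_k\,\rho_k/r_k\qquad\text{for all $i$ and $I$},
\end{equation}
with a constant $C_2\ge1$.

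Fix $l\neq i$. Put $\theta=|\xi_i^1-\xi_l^1|$ if $I$ lies to the right of the central zone, and $\theta=|\xi_i^0-\xi_l^0|$ otherwise. By Lemma \ref{key}(1), $\theta>0$. On $I$ we can write $\bar y_i-\bar y_l=w+h$, where $w$ is the difference of the two corresponding solutions of \eqref{ode}, and
\[
|h|,|h'|\le C_3r_k/\ell_k .
\]
If $k>1$, then $h=r\,(e_i-e_l)$. Call $I$ \emph{transverse} for the pair $(i,l)$ if $\theta\ge20C_3r_k/\ell_k$. In that case Lemma \ref{cross} gives
\begin{equation}\label{tr}
|B_{il}(I)|\le160\,\rho_k/\theta\lesssim\ell_k\rho_k/r_k .
\end{equation}
Since $r_k/\ell_k\to0$ and there are finitely many pairs, we can fix $K$ so that the two zones of index $K$ are transverse for every pair.

Fix a constant $R\ge1$ with $R\delta\ge20C_3r_k/\ell_k$ for all $k$. Call $l$ \emph{near} $i$ if some datum of $l$ is within $R\delta$ of some datum of $i$. By Lemma \ref{key}(2), at most $N_0$ passages are near $i$, where $N_0\ge1$ is independent of $\delta$. We estimate three contributions to $B_i(I)$.

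\emph{Passages that are not near $i$.} For these, every zone is transverse. By \eqref{tr} and Lemma \ref{key}(3), their total contribution is
\begin{equation}\label{far}
\lesssim L^a\rho_k/\delta\lesssim k^a2^{-k}L^a\cdot\ell_k\rho_k/r_k .
\end{equation}

\emph{The set $\mathcal Y$.} At a point of $\mathcal Y$ with $1/5\le z\le4/5$ and $|x|\le1/50$, the velocity satisfies $|\dot x|>|\dot z|/4$. Otherwise we could follow the loop down to $z=0$, and the point would belong to the graph of a passage.

Cut $\mathcal Y$ into at most $2T$ geodesic pieces of length at most $1$, and consider a piece containing such a point. Its velocity is almost constant in our chart. So, for some $j$, we have $|\dot x_j|\ge|\dot z|/5$ and $|\dot x_j|\gtrsim1$ along the whole piece. Extend $\bar y_i$ affinely outside $[0,1]$, so that its slope remains at most $1/100$. The $j$-th coordinate of $x-\bar y_i(z)$ is then monotone along the piece, with speed $\gtrsim1$. Hence the piece contributes $\lesssim\rho_k$. The total is $\lesssim T\rho_k\lesssim L\rho_k/\delta$, which is covered by \eqref{far}.

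\emph{Passages near $i$.} Let $c_2=1/(16N_0)$, and assume $c_1<c_2/20$. We shall arrange that
\begin{equation}\label{e1}
|e_i-e_l|\ge4c_2 .
\end{equation}
Then $B_{il}(I)$ is empty whenever $1<k<K$ and $\theta\le c_2r_k$, because in that case
\[
|w+h|\ge4c_2r_k-3\theta\ge c_2r_k>20\rho_k .
\]

Call a zone \emph{critical} for $(i,l)$ if it is neither of this type nor transverse. This notion does not depend on the vectors $e_i,e_l$. Suppose that $1<k<k'$ are indices of critical zones on the same side. Then $c_2r_k<\theta<20C_3r_{k'}/\ell_{k'}$, so $2^{k'-k}\lesssim(k')^a$, and hence $k'-k\lesssim\log k$. It follows that
\[
\sum_{I\text{ critical}}k^{1-a}\lesssim1,
\]
where $k$ denotes the index of $I$.

Fix $e_l$, and choose $e_i$ uniformly at random in $[-1,1]^m$. On a critical zone we have $r\ge r_k$. So each $z\in I$ belongs to $B_{il}(I)$ with probability at most $20\rho_k/r_k$. Therefore
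\[
X_{il}=\sum_{I\text{ critical}}k^{1-a}\,\frac{|B_{il}(I)|}{\ell_k\rho_k/r_k}
\]
has expectation at most a constant $C_4$. By Markov's inequality, the condition
\begin{equation}\label{e2}
X_{il}\le4N_0C_4
\end{equation}
fails with probability at most $1/(4N_0)$. Condition \eqref{e1} fails with probability at most $4c_2=1/(4N_0)$.

Now choose the vectors $e_i$ one jump at a time. For the jump $i$, require \eqref{e1} and \eqref{e2} for every near passage $l$ whose vector is already fixed, including those that are not jumps. A random choice succeeds with probability at least $1/2$. Both conditions are symmetric in $i$ and $l$, so in the end they hold for all near pairs.

By \eqref{tr} and \eqref{e2}, the near passages contribute $\lesssim k^{a-1}\ell_k\rho_k/r_k$. Together with \eqref{far}, this proves \eqref{bad}.

\smallskip
\textbf{Step 4. The conformal factor.}
Put
\[
\lambda_k=2C_2\Lambda_k\ell_k\rho_k/r_k=2C_2c_1\ell_k/\Lambda_k .
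\]
Then $f_k\lambda_k^2\lesssim c_1\rho_k$, with a constant independent of $c_1$. We fix $c_1$ so small that, for all $k$,
\[
\lambda_k\le\min\{\ell_k,\lambda_0/2\},\qquad f_k(2\lambda_k)^2\le c_0\rho_k .
\]
For small $\delta$ we also have $f_k\le1$, and $\rho_k/\lambda_k\le r_k/\ell_k\le1/100$.

Divide each zone $I$ of index $k$ into equal intervals $I'$ with length in $[\lambda_k,2\lambda_k]$. For each jump $i$, \eqref{bad} shows that $E=I'\setminus B_i(I)$ has at least half the measure of $I'$. By \eqref{force}, Lemma \ref{sew} applies to $\bar y_i$ on $I'$, with $f=f_k$ and $\rho=\rho_k$. It gives a new curve over $I'$ and a function $u_{i,I'}$, to which we assign the index $k$.

Substitute all these new curves into the closed curve of Step 2. The pieces agree to first order at their ends, and near the ends they solve \eqref{ode}. So we obtain a smooth closed curve $\mathcal C$.

Let $(z,x)$ be in the support of $u_{i,I'}$. By the definition of $E$ and Lemma \ref{sew}(2), this point is not in $\mathcal Y$. Also, since all our graphs have slope at most $1$, we have $|\bar y_i(z)-\bar y_l(z)|\ge18\rho_k$ for every $l\ne i$. At this value of $z$, the new curve and the support associated with any passage $l$ lie within $2\rho_k$ of $\bar y_l(z)$. Thus the supports are pairwise disjoint, and each of them meets $\mathcal C$ only along its own piece.

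It follows that $\mathcal C$ is a closed geodesic of $e^{2u}g$, where $u=\sum u_{i,I'}$. For any jump $i$, it is tangent to $(\xi_i^0)^+$. This proves (3).

Item (2) holds because there are at most $T$ jumps. Item (1) follows from Lemma \ref{sew}(3), since
\[
f_k/\rho_k\lesssim k^{2a}\Lambda_k^2\lesssim k^{4a-2}+L^{2a}\lesssim(k+L)^\gamma . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be given by Proposition \ref{prop}, and let $u_*$ be a summand of index $k$. For two points $y,y'$ at distance $t$, put $s=\min\{t,\rho_k\}$. Since $\log(1/s)\gtrsim k+L$, we have
\[
|Du_*(y)-Du_*(y')|\lesssim s\,(k+L)^\gamma\lesssim L^{\gamma-\beta}\omega_\beta(s)\le L^{\gamma-\beta}\omega_\beta(t).
\]
At most two summands contribute to $Du(y)-Du(y')$. Moreover $|u|+|Du|\lesssim\delta L^\gamma$. Hence $\|u\|_\beta\lesssim L^{\gamma-\beta}$, which tends to $0$ with $\delta$.

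If $n\ge3$, then $m\ge2$, and
\[
\int|D^2u|^q\lesssim\sum_{k\ge1}T\,r_k^2\,(k+L)^{q\gamma}\lesssim\delta L^{1+q\gamma}.
\]
This also tends to $0$. Since Lemma \ref{key} provides arbitrarily small $\delta$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Apply Theorem \ref{main} with $U$ and $\varepsilon$ very small, and let $v'\in U$ be tangent to the closed geodesic. There is a diffeomorphism $\Phi$, supported in $W$ and $C^3$-close to the identity, with $d\Phi(v)=v'$. Take $g'=\Phi^*(e^{2u}g)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
Let $(U_j)$ be a countable base of the space of directions, and put $g_0=g$. Suppose that a smooth metric $g_{j-1}$ and closed geodesics $\gamma_1,\dots,\gamma_{j-1}$ of it have been constructed. These curves are nowhere dense in $M$, so some direction of $U_j$ is based at a point off them.

Theorem \ref{main} gives $u_j$, supported away from these curves and with $\|u_j\|_\beta<2^{-j}\varepsilon$, such that $g_j=e^{2u_j}g_{j-1}$ has a closed geodesic $\gamma_j$ tangent to $U_j$. Let $u=\sum u_j$. The tail $\sum_{i>j}u_i$ vanishes on $\gamma_j$ together with its differential. So every $\gamma_j$ is a geodesic of $e^{2u}g$.
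\end{proof}

\begin{rema}\label{rem}
The condition $\beta>2$ enters twice, through the two terms of $\Lambda_k$.

First, each of about $L$ scales of angles may supply enough crossing arcs to cover a tube of radius $\delta$. This produces the factor $L^{2a}$.

Second, a loop may come back in the opposite direction at an arbitrarily small distance from one of its jumps, and such a return gives no shortcut. Separating the two arcs in bounded time requires the lengths $\ell_k$ to be summable, which produces a factor $\ell_k^{-2}$ of order $k^{2a}$.

A proof of the $C^2$ closing lemma along these lines would have to remove both losses.
\end{rema}

\begin{thebibliography}{99}
\bibitem{BT} M. Bessa and M. J. Torres, \emph{The $C^0$ general density theorem for geodesic flows}, arXiv:1304.1069.
\bibitem{BM} K. Burns and V. S. Matveev, \emph{Open problems and questions about geodesics}, arXiv:1308.5417.
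\bibitem{FR} A. Figalli and L. Rifford, \emph{Closing Aubry sets I}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{H} S. Hayashi, \emph{Connecting invariant manifolds and the solution of the $C^1$ stability and $\Omega$-stability conjectures for flows}, Ann. of Math. 145 (1997).
\bibitem{I} K. Irie, \emph{Dense existence of periodic Reeb orbits and ECH spectral invariants}, J. Mod. Dyn. 9 (2015).
\bibitem{LR} T. Leighton and S. Rao, \emph{Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms}, J. ACM 46 (1999).
\bibitem{LU} X. Liu and R. Ures, \emph{A smooth closing lemma for geodesic flows on closed surfaces}, arXiv:2612.39613.
\bibitem{P} C. Pugh, \emph{The closing lemma}, Amer. J. Math. 89 (1967).
\bibitem{PR} C. Pugh and C. Robinson, \emph{The $C^1$ closing lemma, including Hamiltonians}, Ergodic Theory Dynam. Systems 3 (1983).
\bibitem{R} L. Rifford, \emph{Closing geodesics in $C^1$ topology}, J. Differential Geom. 91 (2012).
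\bibitem{X} J. Xue, \emph{Closing lemma and KAM normal form}, arXiv:2207.06208.
\bibitem{E} \emph{A $C^\infty$ closing lemma for geodesic flows on surfaces via equidistribution in every conformal class}, preprint, arXiv:2612.50507.
\end{thebibliography}
\end{document}
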